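\documentclass{article}
\usepackage{times, amsmath, amsthm, amssymb, mathrsfs}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{dfc}[thm]{Definition-Construction}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mT}{\mathscr{T}}
\newcommand{\mW}{\mathscr{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}
\title{Hyperholomorphic Connections on the Tilting Bundles of Springer and Slodowy Varieties}
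\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Azumaya algebra of crystalline differential operators on a flag variety splits near each Springer fiber, and Bezrukavnikov and Mirkovi\'c lifted the summands of the splitting bundle to a tilting bundle in characteristic zero. For every simple group and every nilpotent element, each indecomposable summand of this tilting bundle on the Slodowy variety is shown to carry a canonical irreducible hyperholomorphic connection. This holds for all the complete hyperk\"ahler metrics defined by Nahm's equations with a regular limit, and extends the tautological instantons of Kronheimer and Nakajima from surfaces to arbitrary dimension. As a consequence, the positivity and Koszulity of the noncommutative Springer resolution follow from the maximum principle, without perverse sheaves.
\end{abstract}

\tableofcontents

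\section{Introduction}

In \cite{KN}, P. Kronheimer and H. Nakajima equip the tautological bundles on the resolution of a Kleinian singularity with anti-self-dual connections. The same bundles are the summands of the tilting bundle behind the McKay correspondence. A Kleinian singularity is the smallest Slodowy variety, and quantization in positive characteristic supplies a tilting bundle on every other one. The present article proves that the differential geometry extends as well. For every simple group and every nilpotent element, each indecomposable summand of the tilting bundle carries a canonical unitary connection whose curvature has type $(1,1)$ in all complex structures of the hyperk\"ahler metric (\ref{main2}). The case of the nilpotent element $0$ covers $T^*(G/B)$ and the regular semisimple orbits.

The tilting bundle originates in the work of R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin \cite{BMR}, who split the sheaf of crystalline differential operators on formal neighborhoods of Springer fibers. Bezrukavnikov and Mirkovi\'c \cite{BM} lifted the summands of the splitting bundle to characteristic zero. They proved that the endomorphism algebra has a positive grading, and deduced Lusztig's conjectures on modular representations of Lie algebras in large characteristic. Their proof of positivity passes to perverse sheaves on the affine flag variety of the Langlands dual group and uses Frobenius weights. D. Kaledin \cite{Ka} constructed tilting bundles on general symplectic resolutions, where positivity is expected but not known (see \cite{Hk}). For hypertoric varieties the Azumaya algebras were constructed and split by T. Stadnik \cite{St}, and the resulting tilting bundles are sums of line bundles \cite{MW}. There, as in \cite{KN}, hyperholomorphic connections come from a finite-dimensional hyperk\"ahler quotient \cite{GN}; see \cite{Hi} for other hyperholomorphic line bundles. The summands on a general Slodowy variety are not defined by such a quotient.

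The method used here is to restrict the bundles to twistor lines. A bundle is hyperholomorphic when it is trivial on each line and has a positive real structure. The tilting summands are generated from $\mO$ by reflection functors, and a reflection functor glues a bundle $E$ to its Weyl translate $s^*E$ along a root hyperplane. The key observation is that the gluing map $\gamma$ is a holomorphic map between Hermitian-Einstein bundles which becomes an isometry at infinity. The maximum principle then gives $\|\gamma\|<1$, outside of one degenerate case which is handled algebraically. This inequality makes the glued bundle trivial and positive on twistor lines. Regarding triviality on a twistor line as a form of purity is an idea of C. Simpson \cite{Si}. Proving a purity statement by carrying a positive form through successive reflections is the strategy of B. Elias and G. Williamson \cite{EW}, although hard Lefschetz plays no part below.

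The article is arranged in the following way. Section three begins with the linear algebra of gluing on $\bP^1$, recalls the twistor lines of a Slodowy variety, and develops the notion of a pure bundle. Section four proves that reflection functors preserve purity and applies this to the tilting bundle. It then derives a new proof of the positivity theorem of \cite{BM} and the slope stability of the summands on the nilpotent cone. The corresponding statement for an arbitrary symplectic resolution is not proved, and is recorded as a conjecture. The appendix contains the compactness properties of Nahm's equations and the two maximum principles which are used.

\section{Conventions}

All varieties are over $\bC$. Fix a simple, simply connected group $G$ with compact form $K$ and a maximal abelian subalgebra $\ft_K\subset\fk$. Let $\ft$ be the complexification of $\ft_K$ and $W$ the Weyl group. Conjugation of $\fg$ with respect to $\fk$ is written $a\mapsto\bar a$.

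Fix a homomorphism $\rho:SU(2)\to K$, and let $e,h,f\in\fg$ be the images of the standard basis $e_0,h_0,f_0$ of $\mathfrak{sl}_2$. Every nilpotent orbit arises this way. The Slodowy slice is $S=e+\fg^f$, and
$$Y=S\times_{\ft/W}\ft .$$
The group $W$ acts on $Y$ through $\ft$. The group $\Gm$ acts by $z\cdot(a,b)=(z^2\Ad(z^{-h})a,\,z^2b)$ and contracts $Y$ to $(e,0)$. The word \emph{graded} means $\Gm$-equivariant. Let $Y^\circ\subset Y$ be the open set where $a$ is regular, and let $Y_0^\circ\subset Y_0$ be the fibers over $0\in\ft$. Write $\dim Y_0=2n$ and assume $n>0$.

The Grothendieck-Springer resolution restricts to a small resolution $X\to Y$, which is an isomorphism over $Y^\circ$. The map $X\to\ft$ is smooth. Its fibers are irreducible and symplectic, with a form of weight $2$, and each meets $Y^\circ$. A weight $\lambda$ defines a line bundle $\mO(\lambda)$, ample on $X$ when $\lambda$ is strictly dominant, and $w^*\mO(\lambda)\cong\mO(w^{-1}\lambda)$ on $Y^\circ$. For a Weyl chamber $\mC$, let $X_\mC$ be the $W$-translate of $X$ on which the $\mO(\lambda)$ with $\lambda\in\mC$ are ample.

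A graded vector bundle on $Y^\circ$ is \emph{admissible} if it extends to a vector bundle on every $X_\mC$. The complement of $Y^\circ$ in $X_\mC$ has codimension at least two, so the extensions are unique and morphisms extend. The extensions are denoted by the same letter. Morphisms of degree $d$ are written $\Hom(E,E')_d$.

For $v=(v_0,v_1)\in\bC^2$ set $jv=(-\bar v_1,\bar v_0)$. Hermitian forms are linear in the first variable. A unitary connection on a hyperk\"ahler or hypercomplex manifold is \emph{hyperholomorphic} if its curvature has type $(1,1)$ in each of the complex structures $I_v$, $[v]\in\bP^1$.

\section{Vector bundles on twistor lines}

\subsection{Some linear algebra on the projective line}

The following computation is the source of all positivity in the article.

\begin{lem}\label{linalg}
Let $V$ and $V'$ be Hermitian vector spaces of the same dimension, and let $\gamma:V\to V'$ have operator norm $\|\gamma\|<1$. Let $F\subset(V\oplus V')\otimes\mO_{\bP^1}(1)$ be the sheaf of pairs $(x,x')$ such that
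$$x'=\gamma x\ \text{ at }[1:0],\qquad x=\gamma^*x'\ \text{ at }[0:1].$$
Then $F$ is a trivial bundle, and there is a positive definite Hermitian form $N$ on $H^0(F)$ with
$$\langle x(v),x(jv)\rangle-\langle x'(v),x'(jv)\rangle=-v_0v_1\,N\big((x,x'),(x,x')\big).$$
\end{lem}
\begin{proof}
The degree of $F$ is zero. A section of $F(-1)$ is a pair of vectors with $x'=\gamma x$ and $x=\gamma^*\gamma x$, so it vanishes. Hence $F$ is trivial.

The sections of $F$ are
$$x(v)=v_0p+v_1\gamma^*q,\qquad x'(v)=v_0\gamma p+v_1q,\qquad p\in V,\ q\in V'.$$
In the left side of the asserted formula, the coefficients of $v_0^2$ and $v_1^2$ cancel because $\langle p,\gamma^*q\rangle=\langle\gamma p,q\rangle$. What remains is
$$-v_0v_1\big(|p|^2-|\gamma p|^2+|q|^2-|\gamma^*q|^2\big).$$
\end{proof}

\subsection{The twistor lines of a Slodowy variety}

For a unit vector $v\in\bC^2$, let $u_v\in SU(2)$ be the matrix with columns $v$ and $jv$. The formula
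$$\sigma(a,b)=\big(\Ad(\rho(u_{(0,1)}))^{-1}\bar a,\ \bar b\big)$$
defines an antiholomorphic automorphism of $Y$. It commutes with $W$ and satisfies $\sigma(z\cdot y)=\bar z\cdot\sigma(y)$ and $\sigma^2(y)=(-1)\cdot y$.

\begin{df}
A \emph{real line} is a $\Gm$-equivariant morphism $\ell:\bC^2\to Y$ such that $\ell(jv)=\sigma\ell(v)$. It \emph{lies in} $Y^\circ$ if $\ell(v)\in Y^\circ$ for all $v\neq0$.
\end{df}

The real lines form a real affine algebraic set. The $\ft$-component of a real line is the quadratic map given on unit vectors by
$$b_\tau(v)=\tau(\Ad(u_v)e_0),$$
for a unique linear map $\tau:\su\to\ft_K$, extended complex linearly. Set $r_\tau(v)=\tau(\Ad(u_v)h_0)\in i\ft_K$.

Call $\tau$ \emph{regular} if $\alpha\circ\tau\ne0$ for every root $\alpha$. The regular $\tau$ form the complement of finitely many subspaces of codimension three, so they form a connected set. For regular $\tau$, the quadratic form $\alpha\circ b_\tau$ has two simple zeros $[v]$ and $[jv]$. At these, $\alpha\circ r_\tau$ takes nonzero real values of opposite signs. A chamber $\mC$ is \emph{adapted} to $(\tau,v)$ if $\alpha^\vee$ has on $\mC$ the sign of $\alpha(r_\tau(v))$, for every root $\alpha$ vanishing at $b_\tau(v)$. (Other orientation conventions reverse all of these signs at once, which affects nothing below.)

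\begin{dfc}
Let $M(\tau)$ be the set of solutions $T:(0,\infty)\to\Hom(\su,\fk)$ of Nahm's equations
$$\tfrac{d}{dt}T([\xi,\eta])=-[T(\xi),T(\eta)]$$
such that $T-\rho/t$ is bounded near $t=0$ and $\lim_{t\to\infty}T$ is $K$-conjugate to $\tau$.

Near $t=0$, a complex gauge transformation equal to $1$ at $0$ brings the pair $(\frac{d}{dt}+\frac12T(h_0),\,T(e_0))$ to the form $(\frac{d}{dt}+\frac{h}{2t},\,\Ad(t^{-h/2})a)$. The element $a\in S$ is unique and depends continuously on the germ of $T$ \cite{Kr2}. Applying this to the solution $\Ad(\rho(u_v))^{-1}\circ T\circ\Ad(u_v)$ gives an element $a_T(v)\in S$. Set $\ell_T=(a_T,b_\tau)$, extended equivariantly to $\bC^2$.
\end{dfc}

The next theorem collects the known description of these spaces. For $\rho=0$ see \cite{Kr1}, \cite{Bq} and \cite{Ko}. For $\tau=0$ see \cite{Kr2}, together with the asymptotics in \cite{Bq}. For the addition of a pole and for completeness see \cite{Bi1}, \cite{AB} and \cite{Bi2}.

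\begin{thm}\label{nahm}
Each $\ell_T$ is a real line.
\begin{enumerate}
\item For regular $\tau$, the $L^2$ metric makes $M(\tau)$ a complete connected hyperk\"ahler manifold of dimension $4n$. If $\mC$ is adapted to $(\tau,v)$, then $T\mapsto\ell_T(v)$ lifts to a holomorphic symplectic isomorphism from $(M(\tau),I_v)$ to the fiber of $X_\mC$ over $b_\tau(v)$. Near $[v]$, these maps identify the twistor space with the pullback of $X_\mC$ along $b_\tau$, modulo $\Gm$. The real structure is induced by $(\sigma,j)$.
\item The map $T\mapsto\ell_T(v)$ is a bijection $M(0)\to Y_0$. The preimage $M^\circ$ of $Y_0^\circ$ does not depend on $v$. It is a connected hyperk\"ahler manifold with twistor space $(Y_0^\circ\times(\bC^2\setminus0))/\Gm$.
\end{enumerate}
\end{thm}

A solution $T\in M(\tau)$ will often be identified with its line $\ell_T$. For $R>0$, the rescaling $(R\cdot T)(t)=R^2T(R^2t)$ maps $M(\tau)$ to $M(R^2\tau)$. It multiplies distances by $R$, and $\ell_{R\cdot T}=R\cdot\ell_T$. For $w\in W$ one has $M(w\tau)=M(\tau)$, and the two families of lines differ by the action of $w$ on $Y$.

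Two standard facts of twistor theory will also be used (\cite{HKLR}, \cite{CS}, \cite{KV}).
\begin{itemize}
\item In a holomorphic fibration over $\bP^1$ with a real structure covering the antipodal map, the real sections with normal bundle $\mO(1)^{2m}$ form a hypercomplex manifold. Evaluation at $[v]$ is $I_v$-holomorphic. In the hyperk\"ahler case the metric is computed from the fiberwise symplectic form, so it varies smoothly in families.
\item (Ward correspondence.) Consider a holomorphic bundle on the fibration which is trivial on these sections and has a positive real structure. Its spaces of global sections along the lines form a Hermitian bundle with a hyperholomorphic connection. In each complex structure $I_v$, this is the Chern connection of the restriction to the fiber over $[v]$. Parallel sections correspond to holomorphic sections on the twistor space.
\end{itemize}

\subsection{Pure bundles}

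Let $E$ be admissible and $\tau$ regular. By \ref{nahm}, $E$ defines a vector bundle on the twistor space of $M(\tau)$. Denote its restriction to the twistor line of $T$ by $E_T$. If $\ell_T$ lies in $Y^\circ$, a section of $E_T$ is an equivariant map $v\mapsto x(v)\in E_{\ell_T(v)}$. The same description defines $E_\ell$ for any real line $\ell$ in $Y^\circ$. The shift of grading $\langle1\rangle$ is normalized by $(E\langle1\rangle)_T=E_T\otimes\mO(1)$.

A \emph{pairing} on $E$ is an algebraic family of perfect sesquilinear forms
$$Q:E_y\times E_{\sigma y}\to\bC\quad(y\in Y^\circ),\qquad Q(z\cdot x,\bar z\cdot x')=Q(x,x').$$
The part of the twistor space outside of $Y^\circ$ has codimension at least two, so a pairing extends to the whole twistor space and remains perfect. For $x,x'\in H^0(E_T)$, the function $Q(x(v),x'(jv))$ is holomorphic on $\bP^1$. Its constant value is denoted $\langle x,x'\rangle_T$.

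\begin{df}
An admissible bundle $E$ is \textbf{pure} if it has a pairing such that, for all regular $\tau$ and all $T\in M(\tau)$, the bundle $E_T$ is trivial and $\langle\ ,\ \rangle_T$ is a positive definite Hermitian form.
\end{df}

By the Ward correspondence, a pure bundle has a hyperholomorphic connection on every $M(\tau)$ with $\tau$ regular. The trivial bundle is pure. Sums, tensor products, duals and $W$-translates of pure bundles are pure. Rescaling by $R>0$ preserves the forms $\langle\ ,\ \rangle_T$.

\begin{lem}\label{constant}
For an admissible bundle $E$, the degree of $E_T$ is independent of the regular parameter $\tau$ and of $T\in M(\tau)$. If every $E_T$ is trivial and a pairing makes every $\langle\ ,\ \rangle_T$ a definite Hermitian form, then all of these forms have the same sign.
\end{lem}
\begin{proof}
Both invariants are constant on $M(\tau)$, which is connected. A general line of $M(\tau)$ lies in $Y^\circ$, and by \ref{local} it deforms to a line of $M(\tau')$ for all $\tau'$ near $\tau$. The invariants are therefore locally constant on the connected set of regular $\tau$.
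\end{proof}

\begin{pro}\label{line}
Every $\mO(\lambda)$ has a grading in which it is pure.
\end{pro}
\begin{proof}
By \ref{constant}, the grading can be chosen so that every $\mO(\lambda)_T$ has degree zero.

A $G$-equivariant line bundle on $\fg^{reg}\times_{\ft/W}\ft$ is determined by the character of the maximal torus at a point $(b,b)$. Conjugation with respect to $K$ inverts this character. Hence $\overline{\sigma^*\mO(\lambda)}\cong\mO(-\lambda)$, which gives a family $Q$ of perfect sesquilinear forms. The units on $Y^\circ$ are constant, so $Q$ is unique up to a scalar and is homogeneous. If $x$ generates $H^0(\mO(\lambda)_T)$, then $Q(x(v),x(jv))$ is a homogeneous holomorphic function without zeros on $\bC^2\setminus0$. Thus $Q$ has degree zero and is a pairing.

The formula $(x,x')\mapsto\overline{Q(x',(-1)\cdot x)}$ defines another pairing, which must be a constant multiple of $Q$. Therefore $\overline{\langle x,x\rangle_T}/\langle x,x\rangle_T$ is independent of $\tau$ and $T$. After multiplying $Q$ by a scalar, all of the forms are real. By \ref{constant} they can be made positive.
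\end{proof}

From now on $\mO(\lambda)$ carries this grading.

\begin{pro}\label{homs}
Let $E$ and $E'$ be pure.
\begin{enumerate}
\item $\Hom(E,E')_d=0$ for $d<0$.
\item Every graded direct summand of $E$ is pure.
\item If $E$ and $E'$ are indecomposable, then $\End(E)_0=\bC$ and every nonzero element of $\Hom(E,E')_0$ is an isomorphism.
\end{enumerate}
\end{pro}
\begin{proof}
By \ref{nahm}, every point of $Y^\circ$ is on some $\ell_T$ with $\tau$ regular. A morphism of degree $d$ restricts to a map $E_T\to E'_T\otimes\mO(d)$, which vanishes for $d<0$. This proves the first statement.

If $E_1$ is a summand of $E$, then $(E_1)_T$ is trivial and $\langle\ ,\ \rangle_T$ is positive on its sections. So $Q$ restricts to a perfect form on $E_1$ at every point of every line, and $E_1$ is pure.

The transpose of $\phi\in\Hom(E,E')_0$ with respect to the pairings is a morphism $\phi^*\in\Hom(E',E)_0$. It restricts to the Hermitian adjoint on each $H^0(E'_T)$. Hence $\phi^*\phi$ is nilpotent only if $\phi=0$. If $E$ is indecomposable, $\End(E)_0$ is a finite-dimensional local algebra, and this shows that its radical is zero. For $0\ne\phi\in\Hom(E,E')_0$, the endomorphisms $\phi^*\phi$ and $\phi\phi^*$ are then nonzero scalars.
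\end{proof}

\subsection{Extension to the cone and irreducibility}

Purity imposes no condition at $\tau=0$. The next proposition shows that the condition there is automatic. It controls the behavior of a pure bundle at infinity in $M(\tau)$.

\begin{pro}\label{cone}
If $E$ is pure and $\ell_0\in M^\circ$, then $E_{\ell_0}$ is trivial and its form is positive definite.
\end{pro}
\begin{proof}
Let $U$ be the neighborhood of $\ell_0$ in the space of real lines given by \ref{local}. The lines with non-regular $\tau$ form a union $\Sigma$ of submanifolds $\Sigma_\alpha=\{\alpha\circ\tau=0\}$ of codimension three, all passing through $\ell_0$. For $\ell\in U\setminus\Sigma$, the bundle $E_\ell$ is trivial and positive.

The lines of $U$ are sections of $Z=(Y^\circ\times(\bC^2\setminus0))/\Gm$, which is smooth over $\ft\otimes\mO(2)$. Pull $Z$ back along the multiplication map
$$\ft\otimes H^0(\mO(1))\otimes\mO(1)\longrightarrow\ft\otimes\mO(2),$$
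with the induced real structure. The real sections over $U$ form a manifold $\widehat U\cong U\times\ft_K$. Their normal bundles are sums of copies of $\mO(1)$, so $\widehat U$ is hypercomplex. Give it any metric which is Hermitian for all $I_v$. Let $d_\alpha$ be the distance to the preimage of $\Sigma_\alpha$.

Fix $v$ and an algebraic section $\varphi$ of $E^*$ near $\ell_0(v)$. For $\ell\notin\Sigma$, let $e^{u(\ell)}$ be the norm of the functional $x\mapsto\varphi(x(v))$ on $H^0(E_\ell)$. By \ref{subharm}, $u$ is subharmonic on $\widehat U$ away from $\Sigma$, for the Laplacian $\Delta$ attached to $I_v$. The function $e^u$ is continuous and semialgebraic on $U\setminus\Sigma$. The \L ojasiewicz inequality \cite[2.6]{BCR} therefore gives
$$u\le A\Big(1+\sum_\alpha|\log d_\alpha|\Big)$$
on a small ball $B$ centered over $\ell_0$, for some constant $A$. In particular, $\max(u,0)\in L^2(B)$.

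The operator $\Delta$ differs from a positive multiple of the Riemannian Laplacian by a smooth vector field, and the codimension of $\Sigma_\alpha$ is three. So $\Delta d_\alpha^{-1/2}$ is a negative multiple of $d_\alpha^{-5/2}$ plus $O(d_\alpha^{-3/2})$, and is negative once $B$ is small. For $\epsilon>0$ the function
$$u_\epsilon=\max\Big(0,\ u-\epsilon\sum_\alpha d_\alpha^{-1/2}\Big)$$
vanishes near $\Sigma$, and is thus subharmonic on all of $B$. Its $L^2$ norm is bounded independently of $\epsilon$. The interior estimate for subsolutions \cite[8.17]{GT} bounds $u_\epsilon$ uniformly on a smaller ball. Hence $u$ is bounded above near $\ell_0$.

Choose lines $\ell_k\to\ell_0$ outside of $\Sigma$, and orthonormal bases $\{x_{k,i}\}_i$ of $H^0(E_{\ell_k})$. By the previous paragraph, $x_{k,i}(v)$ is bounded in $k$ for each fixed $v$. The sections are then uniformly bounded. Otherwise, dividing by their supremum norms and passing to a limit would give a nonzero section of $E_{\ell_0}$ which vanishes at every $v$. So a subsequence converges to sections $x_i$ of $E_{\ell_0}$ with $Q(x_i(v),x_{i'}(jv))=\delta_{ii'}$. These are linearly independent at every point, and they form an orthonormal trivialization.
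\end{proof}

\begin{pro}\label{irred}
Let $E$ be pure and indecomposable, with $\Ext^{i}_X(E,E)=0$ for $i>0$. Then the connection on $E$ is irreducible on $M^\circ$ and on $M(\tau)$ for every regular $\tau$.
\end{pro}
\begin{proof}
The variety $X$ has trivial canonical bundle, and $\mathcal{E}nd(E)$ is self-dual with no higher cohomology. By Grothendieck duality, $\End(E)$ is a maximal Cohen-Macaulay module on $Y$. Its restriction to $Y_0$ is again maximal Cohen-Macaulay, so
$$\End(E|_{Y_0^\circ})=\End(E)/\ft^*\End(E).$$
By \ref{homs}, this algebra vanishes in negative degrees and equals $\bC$ in degree zero.

A parallel endomorphism on $M^\circ$ is a holomorphic endomorphism $P(y,v)$ of $E$ on $Y_0^\circ\times(\bC^2\setminus0)$ which is invariant under $\Gm$. It extends across $v=0$ by Hartogs' theorem. Its Taylor coefficients of order $k$ in $v$ are holomorphic endomorphisms of $E|_{Y_0^\circ}$, homogeneous of degree $-k$. They are algebraic, being homogeneous sections of a reflexive sheaf on the normal cone $Y_0$. Hence $P$ is a scalar.

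Now let $P$ be a parallel orthogonal projection on $M(\tau)$, and transport it to $M(R^{-2}\tau)$ by rescaling. By \ref{local} and \ref{cone}, these manifolds and their connections converge smoothly to $M^\circ$ and its connection as $R\to\infty$, on compact subsets of $M^\circ$. The projections are bounded and parallel, so a subsequence converges to a parallel projection of the same rank on $M^\circ$. Therefore $P$ is $0$ or $1$.
\end{proof}

\section{The tilting bundle on a Slodowy variety}

\subsection{Reflection functors}

Fix a root $\alpha$ with reflection $s$. Let $H$ denote the divisor $\{\alpha=0\}$ in $Y$ or in any $X_\mC$. In $Y$ it is fixed pointwise by $s$. Call $b\in\ker\alpha$ \emph{generic} if only the roots $\pm\alpha$ vanish at $b$.

Let $y\in Y\setminus Y^\circ$ lie over a generic $b$. Near $y$, the variety $Y$ is $s$-equivariantly the product of a smooth variety with the three-dimensional quadric cone, which is the variety $Y$ for $\mathfrak{sl}_2$ and $e=0$. The quotient $Y/s$ is smooth at this point. The fiber of $X_\mC$ over $y$ is a projective line with normal bundle $\mO(-1)^2\oplus\mO^m$. The \emph{$\alpha$-degrees} of an admissible bundle are the degrees of its summands on these curves, for chambers on which $\alpha^\vee>0$. For instance, the $\alpha$-degree of $\mO(\lambda)$ is $\langle\lambda,\alpha^\vee\rangle$.

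\begin{dfc}
For an admissible bundle $E$, set $E'=s^*E$. Over $Y^\circ\cap H$ there is a tautological identification $\gamma:E|_H\to E'|_H$. Define a graded vector bundle on $Y^\circ$ by
$$\Theta_\alpha E=\{(x,x')\in E\oplus E'\ :\ x'|_H=\gamma(x|_H)\}.$$
Equivalently, $\Theta_\alpha E=q^*q_*E$ for the double cover $q:Y^\circ\to Y^\circ/s$.
\end{dfc}

\begin{lem}\label{glue}
Suppose that the $\alpha$-degrees of $E$ lie in $\{0,1\}$.
\begin{enumerate}
\item If $\alpha^\vee>0$ on $\mC$, then $\gamma$ is regular on $H\subset X_\mC$. If $\alpha^\vee<0$ on $\mC$, then $\gamma^{-1}$ is regular there.
\item If all $\alpha$-degrees are $0$, these maps are isomorphisms. Otherwise, for $\alpha^\vee>0$ on $\mC$, the section $\det\gamma$ has a zero in the fiber of $X_\mC$ over every $b\in\ker\alpha$.
\item $\Theta_\alpha E$ is admissible, and all of its $\alpha$-degrees are $0$.
\end{enumerate}
\end{lem}
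\begin{proof}
Let $y$ be as above. On the curve over $y$, the bundle $\mathcal{E}nd(E)$ has degrees at least $-1$ and the conormal bundle has nonnegative degrees. The splitting of $E$ on the curve therefore extends to its formal neighborhood. So over the completion of $Y$ at $y$, $E$ is a sum of copies of $\mO$ and $\mO(\lambda)$, where $\langle\lambda,\alpha^\vee\rangle=1$. In particular, the $(-\alpha)$-degrees of $E$ are the negatives of its $\alpha$-degrees.

For $\mO$, the map $\gamma$ is the identity. For $\mO(\lambda)$ and $\alpha^\vee>0$, it is a rational section of $\mO(-\alpha)|_H$ whose divisor is a multiple of the exceptional divisor $D\subset H$. Both $\mO(-\alpha)$ and $D$ have degree $-2$ on the curve, so this divisor is $D$. In the same way, $\gamma^{-1}$ has divisor $D$ when $\alpha^\vee<0$. The points of $H\setminus Y^\circ$ over non-generic $b$ have codimension at least two in the smooth variety $H\subset X_\mC$. This proves the first statement and the first half of the second.

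If some $\alpha$-degree is $1$, the zero divisor of $\det\gamma$ is nonempty and $\Gm$-stable, so it meets the fiber over $0$. It contains no fiber of $H\to\ker\alpha$, so it is flat over $\ker\alpha$. Its image is thus open and $\Gm$-stable and contains $0$. Hence the image is all of $\ker\alpha$.

If $\alpha^\vee>0$ on $\mC$, the kernel of the surjection
\begin{equation}\label{kernel}
E\oplus E'\to E'|_H,\qquad(x,x')\mapsto x'-\gamma x
\end{equation}
is a vector bundle on $X_\mC$ extending $\Theta_\alpha E$. For the other chambers use $x-\gamma^{-1}x'$. Finally, $\mO$ and $\mO(\lambda)$ define maximal Cohen-Macaulay modules at $y$. These are free over the smooth quotient $Y/s$, so $\Theta_\alpha E$ is free near $y$.
\end{proof}

For the simple roots $\alpha_1,\dots,\alpha_r$, write $\Theta_i=\Theta_{\alpha_i}$. Let $\theta$ be the root for which $\theta^\vee$ is the highest coroot. Choose a weight $\lambda_0$ with $\langle\lambda_0,\theta^\vee\rangle=1$, and set
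$$\Theta_0E=\mO(\lambda_0)\otimes\Theta_{-\theta}\big(\mO(-\lambda_0)\otimes E\big).$$
Line bundles of $\theta$-degree zero descend along $q$, so the choice of $\lambda_0$ is immaterial.

\begin{df}
Let $\mT$ be the smallest class of graded bundles on $Y^\circ$ which contains $\mO$ and is closed under $\Theta_0,\dots,\Theta_r$, shifts of grading, finite direct sums and graded direct summands.
\end{df}

\begin{lem}\label{degrees}
Every $E\in\mT$ is admissible, and its $\beta$-degrees lie in $\{0,1\}$ for every positive root $\beta$.
\end{lem}
\begin{proof}
It must be checked that each $\Theta_i$ preserves these properties. For $i>0$, \ref{glue} gives admissibility and the case $\beta=\alpha_i$. For any other positive $\beta$, the $\beta$-degrees of $\Theta_iE$ are those of $E\oplus s_i^*E$, and $s_i\beta$ is positive.

The $(-\theta)$-degrees of $\mO(-\lambda_0)\otimes E$ lie in $\{0,1\}$. So $\Theta_0E$ is admissible, and all of its $\theta$-degrees are $1$. For any other positive $\beta$, its $\beta$-degrees are those of $E\oplus(\mO(\theta)\otimes s_\theta^*E)$. Either $\langle\theta,\beta^\vee\rangle=0$ and $s_\theta\beta=\beta$, or $\langle\theta,\beta^\vee\rangle=1$ and $s_\theta\beta$ is negative. In both cases the degrees lie in $\{0,1\}$.
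\end{proof}

The only input from representation theory is the following theorem. It is proved by reduction to the localization theorem of \cite{BMR}, and does not involve perverse sheaves.

\begin{thm}\label{bm}\cite[1.5, 2.3--2.5]{BM}
For $E,E'\in\mT$ one has $\Ext^i_X(E,E')=0$ for all $i>0$, and some object of $\mT$ is a tilting generator of $D^b(Coh(X))$.
\end{thm}

\begin{rem}
In \cite{BM} the tilting generator is a sum of objects obtained from $\mO$ by reflection functors on the whole Grothendieck-Springer resolution, and is then restricted to the slice. Over the regular locus their braid group action is the action of $W$ and of line bundles, so their functors are the $\Theta_i$ there. Their objects are vector bundles, and are hence the extensions of those in $\mT$. The opposite sign convention for weights replaces $\mT$ by its dual, which has no effect on purity.
\end{rem}

Up to shift, $\mT$ has finitely many indecomposable objects $E_1,\dots,E_m$. These are the indecomposable summands of the \emph{Bezrukavnikov-Mirkovi\'c tilting bundle} on $X$.

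\subsection{The gluing map is a contraction}

\begin{thm}\label{main1}(Main Theorem 1)
Let $E$ be a pure bundle whose connection is irreducible on $M(\tau)$ for every regular $\tau$. Suppose that its $\alpha$-degrees lie in $\{0,1\}$ and are not all zero. Then $(\Theta_\alpha E)\langle1\rangle$ is pure.
\end{thm}
\begin{proof}
The bundle $E'=s^*E$ is pure with the pairing $Q'=s^*Q$. Define
$$\widetilde Q\big((x,x'),(x_1,x_1')\big)=\frac{Q(x,x_1)-Q'(x',x_1')}{\alpha}$$
on $\Theta_\alpha E$. This is regular, because $\gamma$ identifies $Q$ with $Q'$ along $H$. Extend $\gamma$ locally to an isomorphism $E\cong E'$. In a frame consisting of vectors $(x,\gamma x)$ and $(0,\alpha x')$, the matrix of $\widetilde Q$ along $H$ has a zero second diagonal block and invertible off-diagonal blocks. So $\widetilde Q$ is perfect. Since $\alpha$ has degree two, $\widetilde Q$ is a pairing on $(\Theta_\alpha E)\langle1\rangle$.

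Fix a regular $\tau$. Let $[v_+]$ and $[v_-]=[jv_+]$ be the zeros of $\alpha\circ b_\tau$, labeled so that $\alpha^\vee>0$ on the chambers adapted to $v_+$. After a special unitary change of coordinates, $v_+=(1,0)$ and $v_-=(0,1)$. Then $\alpha(b_\tau(v))=\kappa v_0v_1$, where $\kappa$ is real and nonzero because $\alpha(\bar b)=-\overline{\alpha(b)}$.

By \ref{glue}, $\gamma$ is regular on the twistor fiber over $[v_+]$, and $\gamma^{-1}$ is regular on the fiber over $[v_-]$. Evaluation of sections at $v_+$ and at $v_-$ turns them into linear maps
$$\gamma_T:H^0(E_T)\to H^0(E'_T),\qquad\gamma'_T:H^0(E'_T)\to H^0(E_T),$$
which depend smoothly on $T\in M(\tau)$. The first is $I_{v_+}$-holomorphic. If $\ell_T$ lies in $Y^\circ$, then
$$\langle\gamma_Tx,x'\rangle_T=Q'\big(\gamma x(v_+),x'(v_-)\big)=Q\big(x(v_+),\gamma^{-1}x'(v_-)\big)=\langle x,\gamma'_Tx'\rangle_T.$$
Such lines are dense, so $\gamma'_T=\gamma_T^*$ for all $T$.

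The main point is that $\|\gamma_T\|<1$. Consider the function
$$u(T)=\max(0,\log\|\gamma_T\|).$$
It is continuous, and it is subharmonic by \ref{subharm}. The function $\|\gamma_T\|$ is semialgebraic on the lines in $Y^\circ$, hence by continuity on $M(\tau)$. By \ref{semialg}, $M(\tau)$ is a closed semialgebraic set, so $\|\gamma_T\|$ grows at most polynomially in the coefficients of $\ell_T$ \cite[2.6]{BCR}. Thus $u$ has at most logarithmic growth.

Suppose that $R_k\to\infty$ and that the rescaled lines $\ell_k=R_k^{-1}\cdot\ell_{T_k}$ converge to some $\ell_0\in M^\circ$. The reflection $s$ fixes $\ell_0$, so $s\ell_k\to\ell_0$ as well. The two lines $\ell_k$ and $s\ell_k$ pass through the same point $y_k=\ell_k(v_+)$, and each defines a Hermitian norm on $E_{y_k}$. By definition, $\|\gamma_{T_k}\|$ is the norm of the identity map from the first norm to the second. By \ref{cone}, both converge to the positive definite norm defined by $\ell_0$. Therefore $u(T_k)\to0$.

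The Liouville theorem \ref{liouville} now shows that $u=0$, that is, $\|\gamma_T\|\le1$ everywhere. Suppose that equality holds at some $T$. By \ref{subharm}, $\ker(1-\gamma^*\gamma)$ is then a nonzero parallel subbundle of $E$. By irreducibility, $\gamma_T$ is an isometry for every $T$. This is impossible, since $\det\gamma$ has a zero on the twistor fiber over $[v_+]$ by \ref{glue}. Hence $\|\gamma_T\|<1$.

Each twistor line meets $H$ transversally at $[v_+]$ and $[v_-]$. By (\ref{kernel}) and its analogue for $\gamma^{-1}$, the restriction of $(\Theta_\alpha E)\langle1\rangle$ to the line of $T$ is the sheaf $F$ of \ref{linalg} for the map $\gamma_T$. It is therefore trivial, and the form induced by $\widetilde Q$ is $-\kappa^{-1}N$, which is definite. By \ref{constant}, the sign does not depend on $\tau$ or $T$. So either $\widetilde Q$ or $-\widetilde Q$ makes the bundle pure.
\end{proof}

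The excluded case is algebraic.

\begin{lem}\label{degenerate}
Let $E$ be admissible with all $\alpha$-degrees equal to zero. If $\Ext^1_X(E,\Theta_\alpha E)=0$ and $\Ext^2_X(E,E)=0$, then $\Theta_\alpha E\cong E\oplus E\langle-2\rangle$.
\end{lem}
\begin{proof}
By \ref{glue}, $\gamma$ is an isomorphism on $H\subset X$. So there is an exact sequence on $X$,
$$0\to E\langle-2\rangle\to\Theta_\alpha E\to E'\to0.$$
The hypotheses give $\Ext^1_X(E,E')=0$. Therefore $\gamma$ extends to a morphism $\phi:E\to E'$ of degree zero. The locus where $\phi$ is not invertible is closed, $\Gm$-stable and disjoint from the fiber over $0$, so it is empty. The map $(x,x_1)\mapsto(x,\phi x+\alpha\phi x_1)$ is the required isomorphism.
\end{proof}

\subsection{Hyperholomorphic connections on the tilting summands}

\begin{thm}\label{main2}(Main Theorem 2)
Let $E_i$ be an indecomposable summand of the Bezrukavnikov-Mirkovi\'c tilting bundle on $X$, for any simple group $G$ and any nilpotent element $e$.
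\begin{enumerate}
\item Exactly one shift of $E_i$ is pure, and its positive pairing is unique up to a positive scalar.
\item For every regular $\tau$, this pairing defines an irreducible hyperholomorphic connection on $M(\tau)$. In the complex structure $I_v$, its holomorphic bundle is the restriction of $E_i$ to the fiber of $X_\mC$ over $b_\tau(v)$, where $\mC$ is adapted to $(\tau,v)$. In particular, $E_i$ is Hermitian-Einstein on every fiber of $X\to\ft$, including the resolved Slodowy variety.
\item The pairing also defines an irreducible hyperholomorphic connection on the cone $M^\circ$. The connections on $M(R^{-2}\tau)$ converge to it on compact subsets as $R\to\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
It will be shown that every object of $\mT$ is a sum of shifts of pure bundles. This holds for $\mO$. The functors $\Theta_k$ are additive, and graded bundles satisfy the Krull-Schmidt theorem. By \ref{homs}, it is therefore enough to treat $\Theta_kE$ when $E\in\mT$ is pure and indecomposable.

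For $k>0$, set $\alpha=\alpha_k$ and $F=E$. For $k=0$, set $\alpha=-\theta$ and $F=\mO(-\lambda_0)\otimes E$. In both cases $F$ is pure and indecomposable by \ref{line}, and its $\alpha$-degrees lie in $\{0,1\}$ by \ref{degrees}. By \ref{bm}, the groups $\Ext^i_X(F,F)$ and $\Ext^i_X(F,\Theta_\alpha F)$ vanish for $i>0$.

If all $\alpha$-degrees of $F$ are zero, then $\Theta_\alpha F\cong F\oplus F\langle-2\rangle$ by \ref{degenerate}. Otherwise, the connection on $F$ is irreducible by \ref{irred}, and $(\Theta_\alpha F)\langle1\rangle$ is pure by \ref{main1}. For $k=0$, tensoring with $\mO(\lambda_0)$ returns to $\Theta_0E$. This completes the induction.

The shift is unique, because a pure bundle has degree zero on twistor lines. Two pairings differ by an element of $\End(E_i)_0=\bC$. The remaining statements follow from the Ward correspondence, \ref{cone}, \ref{irred} and \ref{local}.
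\end{proof}

\begin{rem}
No differential equation is solved in constructing the connections. Once the twistor lines are known, the Hermitian metric on each summand is computed from the previous ones by the formula for $N$ in \ref{linalg}. In particular, it is a semialgebraic function of the line.
\end{rem}

Give each $E_i$ its pure grading. The next corollary is a theorem of Bezrukavnikov and Mirkovi\'c \cite[Sections 5, 6]{BM}, and only its proof is new. It is the positivity statement for which their proof of Lusztig's conjectures uses perverse sheaves.

\begin{cor}
The algebra $A=\End(\bigoplus_iE_i)$ is graded in nonnegative degrees, with $A_0=\bC^m$. The noncommutative resolution $A/\ft^*A$ of $Y_0$ is a Koszul algebra.
\end{cor}
\begin{proof}
The first statement follows from \ref{main2} and \ref{homs}. The second follows by Kaledin's argument \cite[5.5]{BM}. By positivity, the $k$-th term of a minimal projective resolution of $A_0$ over $A/\ft^*A$ is generated in degrees at least $k$. The central fiber of $X$ has dimension $2n$ and a volume form of weight $2n$. Serre duality thus pairs the generators of degree $d$ in the $k$-th term with those of degree $2n-d$ in the $(2n-k)$-th term. Hence $d=k$.
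\end{proof}

For $e=0$, the variety $Y_0^\circ$ is the regular nilpotent orbit, which has finite Picard group. The graded line bundles on it therefore form a group of rank one. So the degree of a sheaf on the projectivized nilpotent cone is a positive multiple of the degree of its determinant on a line of $M^\circ$.

\begin{cor}
For $e=0$, each $E_i$ is slope stable on the projectivized nilpotent cone.
\end{cor}
\begin{proof}
The bundle $E_i$ has degree zero. Let $F\subset E_i|_{Y_0^\circ}$ be a graded subsheaf of rank $k$, with $0<k<\mathrm{rank}(E_i)$. The map $\det F\to\bigwedge^kE_i$ is nonzero on some line, where the target is trivial. So $\deg F\le0$.

If $\deg F=0$, some power $(\det F)^{\otimes l}$ is the trivial graded line bundle. It defines a holomorphic section of $(\bigwedge^kE_i)^{\otimes l}$ on the twistor space of $M^\circ$, and hence a parallel section. This section is the $l$-th power of a decomposable $k$-vector, so it determines a parallel subbundle of rank $k$. That contradicts irreducibility.
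\end{proof}

\subsection{Examples and a conjecture}

\begin{exa}
Let $G=SL_2$ and $e=0$, so that $M(\tau)$ is the Eguchi-Hanson space. In the complex structure $I_{v_+}$ it is the quotient of
$$\{(z,w)\in\bC^2\times\bC^2:\ z\cdot w=0,\ |z|^2-|w|^2=c>0\}$$
by a circle. For $E=\mO(1)$ one has $\|\gamma\|=|w|/|z|$. This vanishes on the exceptional curve and increases to $1$ at infinity. The bundle $(\Theta_1E)\langle1\rangle$ is trivial of rank two.
\end{exa}

\begin{exa}
Let $G=SL_3$ and $e=0$. The bundle $\Theta_0\mO$ has rank two and is obtained by gluing $\mO$ to $\mO(\theta)$ along $\{\theta=0\}$. Its hyperholomorphic connection on $T^*(G/B)$ is determined by those of the two line bundles and by the scalar gluing map $\gamma$.
\end{exa}

\begin{exa}
If $G$ is simply laced and $e$ is subregular, then $M(\tau)$ is an ALE space. The $E_i$ restrict to the tautological bundles of the McKay correspondence, and \ref{main2} recovers the existence of anti-self-dual connections on them \cite{KN}.
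\end{exa}

Together with the hypertoric case, \ref{main2} suggests the following.

\begin{con}
Consider a conical symplectic resolution whose deformations carry complete hyperk\"ahler metrics asymptotic to a hyperk\"ahler cone. Every indecomposable summand of a tilting bundle obtained from quantization in sufficiently large characteristic is pure after a shift of grading.
\end{con}

By the argument of \ref{homs}, this would imply the expected positivity and Koszulity. The proof given here does not reach that generality. It relies on the generic fiber over each wall being a projective line, so that crossing a wall amounts to gluing two bundles along a divisor.

\section{Appendix on Nahm's equations and subharmonic functions}

This appendix uses only the material of subsection 3.2.

\subsection{Families of twistor lines}

Let $\mW$ be the set of germs at $t=0$ of solutions of Nahm's equations with $T-\rho/t$ bounded. In the variable $\log t$, the function $tT$ obeys an autonomous gradient flow, and $\mW$ is the unstable manifold of the critical point $\rho$ \cite{Kr2}. The flow on $\mW$ is the rescaling $T\mapsto R\cdot T$. A small sphere transverse to the flow therefore defines a continuous function $\|T\|$ on $\mW$ with these properties:
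\begin{itemize}
\item $\|R\cdot T\|=R\|T\|$, and $\|T\|$ is smooth and positive except at $T=\rho/t$.
\item The set $\{\|T\|\le1\}$ is compact, and its elements are defined on $(0,1]$.
\end{itemize}
By continuity and homogeneity, the coefficients of $a_T$ are bounded by a polynomial in $\|T\|$.

\begin{lem}\label{compact}
Let $T_k\in M(\tau_k)$ with $\tau_k\to\tau$, and suppose that $\ell_{T_k}(v)$ is bounded for some fixed $v\ne0$. Then a subsequence converges in $\mW$ to some $T\in M(\tau)$, and the lines converge to $\ell_T$.
\end{lem}
\begin{proof}
Suppose first that $\|T_k\|$ is bounded, and pass to a limit $T\in\mW$. In a standard basis of $\su$, Nahm's equations give
$$T_1''=-(\mathrm{ad}\,T_2)^2T_1-(\mathrm{ad}\,T_3)^2T_1$$
and its cyclic permutations. So $|T_k(t)|^2$ is convex. It is bounded at infinity, and is hence decreasing. The limit $T$ is therefore defined on $(0,\infty)$ and bounded at infinity.

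Nahm's equations are the gradient flow of a polynomial, so $T$ converges to a critical point. This is a commuting triple, conjugate to some $\tau':\su\to\ft_K$. Invariant polynomials take the same values on $b_{\tau'}(v')$ and $b_\tau(v')$ for every $v'$. Hence $\tau'\in W\tau$ and $T\in M(\tau)$.

If $\|T_k\|\to\infty$, apply the above to $\|T_k\|^{-1}\cdot T_k$. The limit is an element $T\in M(0)$ with $\|T\|=1$ and $a_T(v)=e$. By \ref{nahm}, the only element of $M(0)$ with $a_T(v)=e$ is $\rho/t$. This is a contradiction.
\end{proof}

\begin{lem}\label{local}
Let $\tau_0$ be regular or zero, and let $\ell_0\in M(\tau_0)$ lie in $Y^\circ$. A small neighborhood $U$ of $\ell_0$ in the space of real lines is a manifold, and $\ell\mapsto\tau(\ell)$ is a submersion on $U$. Every $\ell\in U$ with $\tau(\ell)$ regular or zero belongs to $M(\tau(\ell))$. The hyperk\"ahler metrics on these fibers vary smoothly with $\tau$.
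\end{lem}
\begin{proof}
The normal bundle of $\ell_0$ in $(Y^\circ\times(\bC^2\setminus0))/\Gm$ is an extension of $\ft\otimes\mO(2)$ by $\mO(1)^{2n}$. It follows that $U$ is a manifold and that $\tau$ is a submersion. It also follows that, for fixed $v$, the map $\ell\mapsto(\ell(v),\tau(\ell))$ is injective near $\ell_0$.

Let $\ell_k\to\ell_0$, with each $\tau_k=\tau(\ell_k)$ regular or zero. By \ref{nahm}, there are $T_k\in M(\tau_k)$ with $\ell_{T_k}(v)=\ell_k(v)$. By \ref{compact}, the lines $\ell_{T_k}$ converge to the unique line of $M(\tau_0)$ through $\ell_0(v)$, which is $\ell_0$. Local injectivity gives $\ell_k=\ell_{T_k}$ for large $k$. The last statement holds because the metrics are computed from the twistor data.
\end{proof}

\begin{cor}\label{semialg}
For regular $\tau$, $M(\tau)$ is a closed semialgebraic subset of the space of real lines.
\end{cor}
\begin{proof}
It is closed by \ref{compact}. The real lines in $Y^\circ$ with parameter $\tau$ and with normal bundle $\mO(1)^{2n}$ in the twistor space form a semialgebraic set. Those belonging to $M(\tau)$ are open and closed in this set, so they form a union of its connected components. They are dense in $M(\tau)$, and the closure of a semialgebraic set is semialgebraic.
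\end{proof}

\begin{lem}\label{growth}
Let $\tau$ be regular, and let $B_R\subset M(\tau)$ be the ball of radius $R$ about a fixed point. There is a constant $A$ such that, for all large $R$, one has $\|T\|\le AR$ on $B_R$ and $\mathrm{vol}(B_R)\ge A^{-1}R^{4n}$.
\end{lem}
\begin{proof}
For the first statement, it suffices to bound the gradient of $\|T\|$ uniformly in $\tau$. By rescaling, assume that $\|T\|=1$. The length of a tangent vector $\delta T$ is the $L^2$ norm of $(-\psi',\,\delta T+[\psi,T])$, for a suitable infinitesimal gauge transformation $\psi$ with $\psi(0)=0$. On $[\frac12,1]$, the solution $T$ is uniformly bounded and $|\psi|\le\|\psi'\|_{L^2}$. So the $L^2$ norm of $\delta T$ on $[\frac12,1]$ is at most a constant times the length of $\delta T$. This $L^2$ norm is a continuous norm on the tangent bundle of $\mW$ over the compact set $\{\|T\|=1\}$. The gradient bound follows.

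For the second statement, choose $\ell_0\in M^\circ$. By \ref{local}, there are $T_k\in M(\tau)$ with $2^{-k}\cdot T_k\to\ell_0$. Moreover, the metrics of $M(4^{-k}\tau)$ converge near the compact arc $\{R\cdot\ell_0:1\le R\le2\}$. After scaling back, the distance from $T_k$ to $T_{k+1}$ is $O(2^k)$. Likewise, the ball of radius $2^k$ about $T_k$ has volume at least a constant times $2^{4nk}$. Summing the distances shows that this ball is contained in $B_R$ for some $R=O(2^k)$.
\end{proof}

\subsection{Two maximum principles}

Let $M$ be a connected hypercomplex manifold with a metric which is Hermitian for all $I_v$. Fix one complex structure, and let $\Delta$ be the trace of $i\partial\bar\partial$. If $M$ is hyperk\"ahler, this is a multiple of the Riemannian Laplacian. The following is a form of the Bochner principle for Hermitian-Einstein bundles.

\begin{lem}\label{subharm}
Let $\gamma:E\to E'$ be a holomorphic map between Hermitian bundles whose Chern connections are hyperholomorphic. Then $\log\|\gamma\|$ is $\Delta$-subharmonic. If $\|\gamma\|\le1$ with equality somewhere, then $\ker(1-\gamma^*\gamma)$ is a nonzero parallel subbundle of $E$.
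\end{lem}
\begin{proof}
A two-form of type $(1,1)$ in every $I_v$ has trace zero. So if $x$ is a holomorphic section, $\Delta|x|^2$ is a positive multiple of $|\nabla x|^2$. In particular, $\Delta\log|x|=0$ at any point where $x\ne0$ and $\nabla x=0$.

At a point $p$ with $\gamma(p)\ne0$, choose unit vectors $x\in E_p$ and $\varphi\in E'^*_p$ with $|\varphi(\gamma x)|=\|\gamma\|$. Extend them to holomorphic sections whose covariant derivatives vanish at $p$. Then
$$\log\|\gamma\|\ \ge\ \log|\varphi(\gamma x)|-\log|x|-\log|\varphi|.$$
Equality holds at $p$, where the Laplacian of the right side vanishes. This proves subharmonicity.

Suppose that $\|\gamma\|\le1$. The strong maximum principle, applied to every exterior power of $\gamma$, shows that $V=\ker(1-\gamma^*\gamma)$ has constant rank. Extend $x\in V_p$ as above. The function $|x|^2-|\gamma x|^2$ has a minimum at $p$, and its Laplacian there is a negative multiple of $|(\nabla\gamma)x|^2$. Hence $(\nabla\gamma)x=0$. The same argument for the transpose of $\gamma$ gives $(\nabla\gamma^*)\gamma x=0$. So $\nabla(\gamma^*\gamma)$ annihilates $V$. Differentiating the equation $(1-\gamma^*\gamma)x=0$ for a smooth section $x$ of $V$ now shows that $V$ is parallel.
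\end{proof}

The asymptotic cone of $M(\tau)$ is singular in general. The last theorem shows that it is enough to control a subharmonic function in the directions of the smooth part of the cone.

\begin{thm}\label{liouville}
Let $\tau$ be regular, and let $u\ge0$ be a continuous subharmonic function on $M(\tau)$ with $u(T)=O(\log(2+\|T\|))$. Suppose that $u(T_k)\to0$ whenever $R_k\to\infty$ and $R_k^{-1}\cdot T_k$ converges to a line of $M^\circ$. Then $u=0$.
\end{thm}
\begin{proof}
Fix $\delta>0$. It is first shown that
\begin{equation}\label{density}
\mathrm{vol}\{T\in B_R:u(T)>\delta\}=o(R^{4n}).
\end{equation}
Fix a unit vector $v$ and a chamber $\mC$ adapted to $(\tau,v)$. Consider the map $T\mapsto R^{-1}\cdot\ell_T(v)$ to the fiber of $X_\mC$ over $R^{-2}b_\tau(v)$. Up to a fixed constant, it carries $R^{-4n}$ times the Riemannian volume to the symplectic volume. By \ref{growth}, it takes $B_R$ into a compact set $L\subset X_\mC$ which is independent of $R$.

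The complement of $Y_0^\circ$ in the central fiber is closed and has measure zero, and $X_\mC\to\ft$ is smooth. So for any $\epsilon>0$, this complement has an open neighborhood $O$ in $X_\mC$ such that $O\cap L$ has volume less than $\epsilon$ in every fiber near the central one. Suppose there were $R_k\to\infty$ and $T_k\in B_{R_k}$ with $u(T_k)>\delta$ and with images outside of $O$. By \ref{compact}, a subsequence of $R_k^{-1}\cdot T_k$ would converge to a line of $M^\circ$, contrary to the hypothesis. This proves (\ref{density}).

The manifold $M(\tau)$ is complete and Ricci-flat. By the mean value inequality of Li and Schoen \cite{LS}, the supremum of $u$ on $B_R$ is at most a dimensional constant $A$ times its average on $B_{2R}$. Write $m(R)=\sup_{B_R}u$. By (\ref{density}) and the volume bound of \ref{growth},
$$m(R)\le A\delta+\tfrac12m(2R)$$
for all large $R$. Iterating gives $m(R)\le2A\delta+2^{-k}m(2^kR)$. The last term tends to zero as $k\to\infty$, because $m$ has logarithmic growth. Since $\delta$ is arbitrary, $u=0$.
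\end{proof}

\end{document}
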